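# Distribution of zeros and masses of holomorphic and plurisubharmonic functions on pseudoconvex domains: test metrics and Blaschke-type conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a pseudoconvex domain in $\mathbb C^n$, $\varphi$ a plurisubharmonic weight, and $\Theta$ a closed positive $(1,1)$-current on $D$. We determine, up to a factor depending only on $n$, the least norm in $L^1(e^{-\varphi})$ of a plurisubharmonic function $u$ with $dd^cu\ge\Theta$. The answer is a supremum of Blaschke integrals of $\Theta$, formed with Kähler metrics whose volume form is at most $e^{-\varphi}$ and whose Ricci curvature is bounded below. Powers of the distance $\delta$ to the boundary are treated in detail. On every bounded pseudoconvex domain with $C^2$ boundary, and for every $\alpha>-1$, a divisor $Z$ lies in the zero divisor of a nonzero holomorphic function $f$ with $\int\log^+|f|\,\delta^\alpha<\infty$ if and only if $\int_Z\delta^{\alpha+2}<\infty$. No convexity, finite type or topological hypothesis is needed.

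Bibliography: 26 titles.

## 1. Introduction

### 1.1. Origins

Let $D\subset\mathbb C^n$ be a bounded domain, $\delta$ the distance to $\partial D$, and $\alpha>-1$. The *Nevanlinna–Djrbashian class* $N_\alpha(D)$ consists of the holomorphic functions $f$ with $\int_D\log^+|f|\,\delta^\alpha<\infty$. The corresponding *Blaschke condition* for a divisor $Z$ is
$$\int_Z\delta^{\alpha+2}<\infty ,\tag{1.1}$$
where the integral is taken with respect to area, with multiplicities.

**Theorem A** (Nevanlinna, Djrbashian; see [4]). *In the unit disc, condition (1.1) characterizes the zero sequences of functions in $N_\alpha$.*

**Theorem B** (Dautov–Henkin [7]). *The same holds for divisors in a smooth strongly pseudoconvex domain with $H^2(D,\mathbb Z)=0$.*

The limiting case $\alpha=-1$ of Theorem B, for the Nevanlinna class, is the theorem of Henkin [5] and Skoda [6].

Khabibullin and Tamindarova [1] embedded conditions of Blaschke type in a general planar theory. They ask when a prescribed set is *contained* in the zero set of a function of restricted growth. Their answer is a family of inequalities indexed by test functions, together with converse theorems. They close with two directions for further work: weighted integral restrictions, and a plurisubharmonic theory on pseudoconvex domains. We pursue both.

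**Main Question.** *Let $D$ be pseudoconvex and $\varphi$ plurisubharmonic. Which closed positive currents $\Theta$ satisfy $\Theta\le dd^cu$ for some plurisubharmonic $u\in L^1(e^{-\varphi})$? In particular, does (1.1) describe the zero subsets of $N_\alpha(D)$ on every smooth pseudoconvex domain?*

**Answer.** *Exactly those currents that satisfy a uniform Blaschke condition with respect to all test metrics (Definition 1). For $N_\alpha(D)$ on a $C^2$ domain, this family of conditions reduces to (1.1).*

The test function method was carried to several variables, for necessary conditions, in [2]. Planar converses were developed further in [3]. For the Nevanlinna class or its weighted versions, sufficiency of the Blaschke condition is known for finite type domains in $\mathbb C^2$ [8], convex domains of finite type [9]–[11], [14], lineally convex domains of finite type [12], and certain convex domains of infinite type in $\mathbb C^2$ [13].

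Those theorems give a function whose divisor is exactly $Z$. They rest on sharp estimates for $\bar\partial$ derived from the special geometry of the boundary. Such estimates are not available in general, and the sup-norm estimate can fail even in finite type [15]. We allow additional zeros, as in [1] and in Miles's theorem on quotient representations [16], and in return we treat all pseudoconvex domains.

Several ideas are borrowed.

- A Monge–Ampère equation coupled with its linearization is used to approximate real convexity constraints by Carlier–Radice [17] and Le [18].
- Estimating such a coupled system on a Kähler manifold by a joint maximum principle follows Chen–Cheng [19].
- Quadratic growth away from a free boundary comes from the obstacle problem [20].
- Using $d\Theta=0$ to control one component of $\Theta$ by another goes back to Malliavin; see [6], [9].

### 1.2. Structure

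The Main Theorem is stated in §2, where its direct part is proved. Its converse part occupies §3. Its specialization to $N_\alpha(D)$ is stated in 1.4 and proved in §4.

### 1.3. Basic notation, definitions and conventions

**1.3.1. Functions and masses.** We write $dd^c=i\partial\bar\partial$ and $\beta=dd^c|z|^2$, and identify volume forms with measures. Plurisubharmonic (psh) functions are not identically $-\infty$. The letter $\Theta$ always denotes a closed positive $(1,1)$-current. For an effective divisor $Z$, the current $\Theta_Z$ equals $dd^c\log|f_Z|$ for each local equation $f_Z$. A function $f$ *vanishes on $Z$* if $dd^c\log|f|\ge\Theta_Z$.

**1.3.2. Kähler metrics.** For a Kähler form $\omega$ put
$$\Delta=\operatorname{tr}_\omega dd^c,\qquad |\nabla u|^2=\operatorname{tr}_\omega(i\partial u\wedge\bar\partial u),\qquad \operatorname{Ric}=-dd^c\log(\omega^n/\beta^n).$$
Balls $B=B(x,r)$ refer to $\omega$, and $\lambda B=B(x,\lambda r)$. The symbol $\operatorname{av}_B$ denotes the mean with respect to $\omega^n$. A ball is *good* if its smaller concentric closed balls are compact and $\operatorname{Ric}\ge-r^{-2}\omega$ on it.

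**1.3.3. Test metrics.**

**Definition 1.** Let $\nu$ be a volume form on $D$. Let $\omega$ be a smooth Kähler form near the closure of an open set $\Omega\Subset D$, and let $d_\omega$ be the $\omega$-distance to $\partial\Omega$. We call $\omega$ a *test metric for $\nu$* if, on $\Omega$,
$$\omega^n\le\nu,\qquad \operatorname{Ric}\ge-(\sup\nolimits_\Omega d_\omega)^{-2}\,\omega .$$
The *Blaschke integral* of $\Theta$ for this metric is
$$I_\omega(\Theta)=\int_\Omega d_\omega^2\;\Theta\wedge\omega^{n-1}.$$

For a test metric, every ball $B(x,d_\omega(x))$ is good.

### 1.4. Special cases of the Main Theorem

**Theorem 1.** *Let $D\subset\mathbb C^n$ be a bounded pseudoconvex domain with $C^2$ boundary, and let $\alpha>-1$.*

(a) *If $M:=\int_D\delta^{\alpha+2}\,\Theta\wedge\beta^{n-1}<\infty$, there is a psh function $u$ on $D$ with*
$$dd^cu\ge\Theta,\qquad \int_D|u|\,\delta^\alpha\beta^n\le C(D,\alpha)\,M .$$

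(b) *A nonzero function in $N_\alpha(D)$ vanishing on an effective divisor $Z$ exists if and only if $Z$ satisfies (1.1).*

**Corollary 1.** *For such $D$ and $\alpha$, a meromorphic function $\Phi$ is a quotient of two functions in $N_\alpha(D)$ if and only if $\int_D\log^+|\Phi|\,\delta^\alpha<\infty$ and its polar divisor satisfies (1.1).*

## 2. Main results

### 2.1. Analysis on good balls

We use four standard facts about a good ball $B=B(x,r)$. The constants depend only on $n$ and the displayed parameters.

**(R1)** (Volume and Laplacian comparison.) Volume doubling holds in $\frac12B$. Put $s=1-\operatorname{dist}(x,\cdot)/r$. There are $c,N>0$ such that every increasing $g\in C^2(0,\frac12)$ satisfies
$$r^2\Delta g(s)\ge c\,(g''-Ng')(s)$$
in the sense of distributions on the annulus $0<s<\frac12$.

**(R2)** [21, Theorem 6.33]. There is a cutoff $\chi\in C_0^\infty(\frac12B)$, with $0\le\chi\le1$ and $\chi=1$ on $\frac14B$, such that $r|\nabla\chi|+r^2|\Delta\chi|\le C$.

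**(R3)** [22]. Let $u\ge0$ on $B$ and $A,q>0$.

- If $\Delta u\ge-Ar^{-2}u$, then $\sup_{B/2}u\le C(\operatorname{av}_Bu^q)^{1/q}$.
- If $\Delta u\le Ar^{-2}u$, then $\operatorname{av}_{B/2}u\le C\inf_{B/2}u$.

The factor $\frac12$ may be replaced by any number below $1$. Applied to $u+m$, these give Harnack's inequality: if $|\Delta u|\le mr^{-2}$, then $\sup_{B/2}u\le C(\inf_{B/2}u+m)$.

**(R4)** [23]. If $B$ lies in a set of Euclidean diameter $R$, then $\operatorname{tr}_\omega\beta(x)\le CR^2r^{-2}$. This is the gradient estimate for the harmonic functions $\operatorname{Re}z_j$ and $\operatorname{Im}z_j$.

Let $\omega$ be a test metric and $0<\varepsilon_0\le1/100$. By doubling, $\Omega$ has a *Whitney cover* by balls $B_i=B(x_i,r_i)$, with $r_i=\varepsilon_0d_\omega(x_i)$, such that the balls $8B_i$ have overlap at most $C(n)$. Let $\chi_i$ be the cutoff (R2) for $4B_i$. Integration by parts gives, for psh $u$,
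$$r_i^2\int\chi_i^2\,dd^cu\wedge\omega^{n-1}\le C\int_{2B_i}|u|\,\omega^n.\tag{2.1}$$

### 2.2. Main Theorem

*Let $D\subset\mathbb C^n$ be a pseudoconvex domain, $\varphi$ a psh function on $D$, and $\nu=e^{-\varphi}\beta^n$. For every $\Theta$,*
$$C_n^{-1}\sup_\omega I_\omega(\Theta)\ \le\ \inf\Big\{\int_D|u|\,d\nu:\ u\ \text{psh},\ dd^cu\ge\Theta\Big\}\ \le\ C_n\sup_\omega I_\omega(\Theta).\tag{2.2}$$
*The supremum is over all test metrics for $\nu$, and $C_n$ depends only on $n$.*

**Proof of the left inequality.** Take $\varepsilon_0=1/100$, sum (2.1) over $i$, and use $\omega^n\le\nu$. ∎

The right inequality is proved in §3.

**Example.** Let $n=1$ and let $\varphi$ be smooth. Then $\nu$ is itself a test metric on each $\Omega\Subset D$, and it is the largest one. The supremum in (2.2) is therefore $\int d^2\,\Theta$, where $d$ is the distance in the metric $\nu$ to the boundary of $D$, including $\infty$. In the disc with $\varphi=0$, this gives the sum $\sum(1-|z_k|)^2$ of Theorem A.

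**Corollary 2.** *Let $D$ be bounded, $\nu(D)<\infty$ and $\sup_\omega I_\omega(\Theta_Z)<\infty$. Then some holomorphic $f\not\equiv0$ vanishes on $Z$ and satisfies $\int\log^+|f|\,d\nu<\infty$. Conversely, the supremum is finite if some $f$ with $\log|f|\in L^1(\nu)$ vanishes on $Z$.*

**Proof.** Take $u\in L^1(\nu)$ with $dd^cu\ge\Theta_Z$. By the Hörmander–Bombieri theorem [26, Theorem 4.4.4], there is $f\not\equiv0$ with $\int|f|^2e^{-2u}\,d\nu<\infty$. Where $Z$ is given in local coordinates by $z_1^k=0$, we have $u\le k\log|z_1|+C$. Hence $f$ vanishes on $Z$. Also $\log^+|f|\le|u|+|f|^2e^{-2u}$. The converse is the left inequality in (2.2). ∎

## 3. Converse theorems

### 3.1. A converse for smooth data

Let $D_1$ be a smoothly bounded strongly pseudoconvex domain. Let $\Theta$, a strictly psh function $\varphi$, and a function $w>0$ be smooth near $\overline{D}_1$. Put $\nu=e^{-\varphi}\beta^n$. The extra weight $w$ is needed only for $\alpha<0$ in Theorem 1. We assume:

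**(W)** There are $p\in[0,1)$ and $C_w$ with the following property. For every Kähler metric and every good ball $B=B(x,r)\subset D_1$ on which $\operatorname{Ric}\ge\frac12dd^c\varphi-r^{-2}\omega$, we have $w\le C_w\,s^{-p}\sup_{B/8}w$ on $B$. Here $s$ is as in (R1).

This is trivial for $w=1$. For a test metric, let $w^\#(x)$ be the supremum of $w$ over $B(x,d_\omega(x)/2)$.

**Theorem 2.** *For each compact $K_0\subset D_1$ and each $\varepsilon>0$, there are a smooth function $U$ on $D_1$ with $dd^cU\ge\Theta$ and a test metric $\omega$ for $\nu$ such that*
$$\int_{K_0}|U|\,w\,d\nu\le C(n,p,C_w)\int_\Omega d_\omega^2\,w^\#\,\Theta\wedge\omega^{n-1}+\varepsilon .\tag{3.1}$$

We may assume $w\ge1$. It suffices to prove (3.1) with $\varepsilon$ replaced by a constant independent of $\Theta$. Indeed, one can then apply the result to a large multiple of $\Theta$ and divide.

The construction is motivated by the problem of minimizing $\int|U|w\,d\nu$ subject to $(dd^cU-\Theta)^n\ge\nu$. Where the Lagrange multiplier $G$ is positive, the constraint is an equality, so $dd^cU-\Theta$ has nonnegative Ricci curvature. We solve a regularization of the Euler–Lagrange system.

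### 3.2. The system

We choose a small $\kappa>0$, and afterwards a small $\eta\in(0,1)$. Constants $C_1,C_2,\dots$ are independent of both. Constants $C_\kappa$ are independent of $\eta$.

Let $\rho$ be a smooth strictly psh defining function of $D_1$. Fix $\chi\in C_0^\infty(D_1)$ with $0\le\chi\le1$ and $\chi=1$ on $K_0$. Choose $c_0>0$ with $\operatorname{supp}\chi\subset\{\rho\le-2c_0\}$, and put $K=\{\rho\le-c_0\}$.

**The background metric.** Let $h$ be a smooth convex function that vanishes on $(-\infty,-\log c_0]$ and has slope $1$ near $+\infty$. Put
$$U_0=A\rho+\frac{n+1}{\kappa}\,h(-\log|\rho|),\qquad \omega_0=dd^cU_0-\Theta,\qquad f_0=\log\frac{\omega_0^n}{e^{\kappa U_0}\nu}.$$
We have $(-dd^c\log|\rho|)^n\asymp|\rho|^{-n-1}\beta^n$. So we can fix $A$, independently of $\kappa$, such that $\omega_0\ge\beta$ and $f_0\ge0$ for all small $\kappa$. Note that $U_0\le0$ on $K$. We also require $\kappa\Theta\le\frac12dd^c\varphi$.

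We need the following results of Cheng and Yau [24, §§1–4]. The metric $\omega_0$ is complete and has bounded geometry. The function $f_0$, being smooth on $\overline D_1$, is bounded with all its covariant derivatives. In the Hölder spaces of this geometry, with $0<a<1$:

- For $f\in C^{3,a}$, the equation $(\omega_0+dd^cV)^n=e^{\kappa V+f}\omega_0^n$ has a unique solution $V\in C^{5,a}$ such that $\omega=\omega_0+dd^cV$ is uniformly equivalent to $\omega_0$. The bounds depend only on the background data and the norm of $f$.
- For this metric, $\Delta-\kappa:C^{5,a}\to C^{3,a}$ is invertible.
- The generalized maximum principle holds: a bounded $C^2$ function has a maximizing sequence along which the upper limit of its complex Hessian is nonpositive.

**The coupling.** Choose a smooth, bounded, nonincreasing function $\sigma:\mathbb R\to[0,\infty)$ and a number $G_*\in(-\eta,-\eta/2)$ such that
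$$\sigma(t)=0\quad(t\ge-\eta/2),\qquad e^{\sigma(G_*)}>\frac{2\sup w}{\kappa\eta},$$
$$(t+\eta)|\sigma'(t)|+(t+\eta)^2|\sigma''(t)|\le\frac1{16n}\quad(t\ge G_*).\tag{3.2}$$
This is possible: near $t=-\eta$, take a small multiple of $-\log(t+\eta)$ plus a constant, and truncate it to the left of $G_*$.

Let $\theta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\zeta\in C_0^\infty(D_1)$, with $0\le\zeta\le1$ and $\zeta=1$ on $K$. For $\ell\in[0,1]$ we seek $V,G\in C^{5,a}$ such that
$$U=U_0+V,\qquad \omega=dd^cU-\Theta\ \text{ is uniformly equivalent to }\omega_0,$$
$$\omega^n=e^{\kappa U+\zeta\sigma(G)}\nu,\qquad(\Delta-\kappa)G=\ell\,b,\tag{3.3}$$
where
$$b=w\big(\chi\,\theta(U)\,e^{-\sigma(G)}-\theta(-U)\big).$$
Solutions are smooth by elliptic regularity. The function $b$ has compact support, because $U\to+\infty$ at $\partial D_1$.

### 3.3. Solvability

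**Lemma 3.1.** *Every solution of (3.3) has the following properties.*

(a) *$G_*\le G\le C_1|\rho|$, where $C_1$ is also independent of $\Theta$. Moreover $G\to0$ at $\partial D_1$, and $\sigma(G)=0$ outside $K$. In particular $\zeta\sigma(G)=\sigma(G)$.*

(b) *$-\kappa^{-1}\sup\sigma\le V\le C_\kappa$. If $\ell=1$, then $V\ge-C_2$, and hence $U\ge-C_3$.*

**Proof.** (a) We have $(\Delta-\kappa)\rho\ge0$, and $b$ has compact support. So the maximum principle gives $G=O(|\rho|)$.

At a minimum point with $G\le G_*$ we would have
$$0\le\Delta G\le-\kappa\eta/2+e^{-\sigma(G_*)}\sup w<0.$$
Hence $G\ge G_*$.

On $\{\rho>-2c_0\}$ we have $b\le0$, so comparison gives $G\ge\eta\rho/(2c_0)$ there. Thus $G\ge-\eta/2$ outside $K$.

At a positive maximum of $G+C_1\rho$ we have $G>0$ and $0\ge\kappa G+\ell b+C_1\Delta\rho$. This forces $b<0$, hence $U<0$ and $\omega^n\le\nu$. By the arithmetic–geometric mean inequality, $\Delta\rho$ is then bounded below by a positive constant depending only on $\rho$ and $\varphi$. This is a contradiction for large $C_1$.

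From now on $\kappa$ is so small that $\kappa G\le\frac12$.

(b) The first two bounds follow from the maximum principle and the identity $\log(\omega^n/\omega_0^n)=\kappa V+\sigma(G)-f_0$. Since $n-\operatorname{tr}_\omega\omega_0\le\log(\omega^n/\omega_0^n)$, we also have
$$\Delta V=n-\operatorname{tr}_\omega\omega_0\le n,\qquad(\Delta-\kappa)V\le\sigma(G).\tag{3.4}$$

Let $\ell=1$ and $Y=V+2(n+1)G$. Outside $K$ we have $(\Delta-\kappa)Y\le0$. So if $\inf Y<0$, the infimum is attained at a point of $K$. If $U\le-1$ there, then $b\le-1$ and
$$\Delta Y\le n+2(n+1)(\tfrac12-1)<0,$$
which is impossible. Thus $V\ge U>-1$ at that point. It follows that $Y\ge-1-2(n+1)$ everywhere, and (a) gives $V\ge-C_2$. ∎

By (3.3),
$$\operatorname{Ric}\ge\tfrac12dd^c\varphi-\kappa\omega-dd^c\sigma(G).\tag{3.5}$$

**Lemma 3.2.** *Every solution satisfies $|\nabla G|^2\le C(G+\eta)$, where $C$ depends on $\eta$ only through $\sup|V|$. In particular, for $\ell=1$,*
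$$|\nabla G|^2\le C_\kappa\,\eta\quad\text{on }\{G=0\}.\tag{3.6}$$

**Proof.** All constants in this proof have the stated dependence. Put
$$F=G+\eta>0,\qquad Q=|\nabla F|^2/F,\qquad P=|\nabla V|^2+\operatorname{tr}_\omega\omega_0,$$
$$S_{j\bar k}=F_{j\bar k}-F_jF_{\bar k}/F,\qquad S'_{jk}=\nabla_j\nabla_kF-F_jF_k/F .$$
Bochner's formula gives
$$F\Delta Q=|S|^2+|S'|^2+\operatorname{Ric}(\nabla F,\overline{\nabla F})+2\operatorname{Re}\langle\partial\Delta F,\partial F\rangle-Q\,\Delta F .$$

Both $F$ and $\Delta F$ are bounded. Since $\operatorname{tr}S=\Delta F-Q$, we have $Q\le C+\sqrt n\,|S|$. By (3.2),
$$|dd^c\sigma(G)|\le\frac{|S|+Q}{16nF}.\tag{3.7}$$
Next, $\beta\le\omega_0$ and $i\partial U_0\wedge\bar\partial U_0\le C_\kappa\omega_0$. Differentiating the equation for $G$ therefore gives
$$|\nabla\Delta F|\le C\big(\sqrt P+|\nabla F|/F\big).$$
Together with (3.5), these estimates yield
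$$F\Delta Q\ge|S|^2-\frac{Q(|S|+Q)}{16n}-CQ-CFP\ge\frac12|S|^2-C-CFP .$$

By (3.4), the function $\Lambda=(1+\sup V-V)^2$ satisfies $\Delta\Lambda\ge2P-C$. So for a large constant $C'$,
$$\Delta(Q+C'\Lambda)\ge\frac{|S|^2/2-C}{F}+P.\tag{3.8}$$
Along a maximizing sequence for $Q+C'\Lambda$, this bounds $|S|$, and hence $Q$. Since $\Lambda$ is bounded, $Q\le C$ everywhere. For $\ell=1$, Lemma 3.1 bounds $\sup|V|$ independently of $\eta$. ∎

**Lemma 3.3.** *The system (3.3) has a solution for $\ell=1$.*

**Proof.** Here constants may depend on $\kappa$ and $\eta$, but not on $\ell$ or on the solution. The Aubin–Yau inequality reads
$$\Delta\log\operatorname{tr}_{\omega_0}\omega\ge\frac{\operatorname{tr}_{\omega_0}dd^c(\kappa V+\sigma(G)-f_0)}{\operatorname{tr}_{\omega_0}\omega}-C\operatorname{tr}_\omega\omega_0 .$$
By (3.7), Lemma 3.2 and the bound $F\ge G_*+\eta$, the right side is at least $-C(P+|S|+1)$. Adding (3.8) and a further multiple of $\Lambda$, we get
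$$\Delta\big(\log\operatorname{tr}_{\omega_0}\omega+Q+C''\Lambda\big)\ge\operatorname{tr}_\omega\omega_0-C .$$
The ratio $\omega^n/\omega_0^n$ is bounded above and below. Hence the maximum principle gives $C^{-1}\omega_0\le\omega\le C\omega_0$.

By Lemma 3.2, the right side of the Monge–Ampère equation is now uniformly Lipschitz in the charts of bounded geometry. A solution with bounded Laplacian and positive Hölder right side has interior $C^{2,a}$ bounds for some $a>0$ [25]. Schauder estimates, applied to the two equations in turn, bound $V$ and $G$ to every order.

Take a smooth compact sublevel set $K_1\supset\operatorname{supp}\zeta$ of $\rho$. For $g\in C^{3,a}(K_1)$, solve the first equation of (3.3) with $g$ in place of $G$. Then solve $(\Delta-\kappa)\widetilde G=b$, again with $g$ in place of $G$ in $b$. The map $\mathcal T:g\mapsto\widetilde G|_{K_1}$ is continuous and compact, by the results quoted in 3.2.

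A solution of $g=\ell\,\mathcal Tg$ gives the solution $G=\ell\widetilde G$ of (3.3), and we have bounded all such solutions. The Leray–Schauder theorem gives a fixed point of $\mathcal T$. ∎

We fix such a solution, and take $\kappa\le1/C_3$.

### 3.4. An integral inequality

**Lemma 3.4.** *There are $C_4$, and a constant $C_0$ independent of $\Theta$, such that the set $E=\{G>0,\ U\le C_4\}$ satisfies*
$$\int_{K_0}|U|\,w\,d\nu\le C(n)\int_EG\,\Theta\wedge\omega^{n-1}+C_0+C_\kappa\eta .$$

**Proof.** Put
$$\Psi=\min\Big(U,\frac{V+C_2}2\Big)=U-\frac12\,(U+U_0-C_2)^+ .$$
Where $U\le0$ we have $\Psi=U$. Where $U\ge0$ we have $\Psi\ge0$, and on $K$ we even have $\Psi\ge U/2$. Thus $\Psi b\ge0$ everywhere. Since $e^{\kappa U}\ge e^{-1}$,
$$\int\Psi b\,\omega^n\ge\frac1{2e}\int_{K_0}(|U|-1)^+\,w\,d\nu.\tag{3.9}$$

Let $H=h_\eta(G)$, where $h_\eta$ is smooth and convex, vanishes for $t\le\eta$, and equals $t-2\eta$ for $t\ge3\eta$. Then $H$ has compact support, $0\le H\le G^+$ and $|G-H|\le2\eta$. By convexity, $(\Delta-\kappa)H\ge0$ wherever $b=0$.

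Choose $\xi\in C_0^\infty(D_1)$, independent of $\eta$, with $0\le\xi\le1$ and $\xi=1$ on $K\cup\{U_0\le C_2\}$. Outside this set $U>0$, $b=0$ and $\Psi\ge0$. Therefore
$$\begin{aligned}\int\Psi b\,\omega^n&=\int\xi\Psi\,(\Delta-\kappa)H\,\omega^n+\int(G-H)(\Delta-\kappa)(\xi\Psi)\,\omega^n\\&\le\int H\,(\Delta-\kappa)\Psi\,\omega^n+C_\kappa\eta .\end{aligned}$$
To justify the error term, note that near $\operatorname{supp}\xi$ the function $\xi\Psi$ is a difference of psh functions bounded independently of $\eta$. Also $\omega\le dd^cU$, and $U$ is locally bounded independently of $\eta$. The Chern–Levine–Nirenberg inequality thus bounds the total variation of $(\Delta-\kappa)(\xi\Psi)\,\omega^n$ by $C_\kappa$.

Now apply Kato's inequality to the minimum defining $\Psi$. On $\{G>0\}$, the second function is a supersolution of $\Delta-\kappa$, by (3.4). The first function is the smaller one only where $U+U_0\le C_2$, hence only where $U\le C_4$. It satisfies $(\Delta-\kappa)U\le n+1+\operatorname{tr}_\omega\Theta$. So
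$$\int H\,(\Delta-\kappa)\Psi\,\omega^n\le\int_EG\,(n+1+\operatorname{tr}_\omega\Theta)\,\omega^n .$$

For $\kappa<1/C_4$ we have $\omega^n\le e\nu$ on $E$. By Lemma 3.1(a), $\int_EG\,\omega^n$ is then bounded independently of $\Theta$. Combine this with (3.9). ∎

### 3.5. Quadratic growth and proof of Theorem 2

Put $\Omega=\{G>0,\ \kappa U<1\}\Subset D_1$, and let $d_\omega$ be the distance to $\partial\Omega$. On $\{G>0\}$ we have $\sigma(G)=0$, so (3.5) becomes
$$\operatorname{Ric}\ge\tfrac12dd^c\varphi-\kappa\omega .$$

On $\Omega$ we have $\omega^n\le e\nu$, so $\operatorname{tr}_\omega\beta$ is bounded below. Apply (R4) to the ball about $x\in\Omega$ of radius $\min(d_\omega(x),\kappa^{-1/2})$. It follows that $d_\omega\le C_5$ once $\kappa$ is small. Take $\kappa\le(4C_5)^{-2}$. Then $e^{-1/n}\omega$ is a test metric for $\nu$ on $\Omega$.

**Lemma 3.5.** *For $x\in E$,*
$$G(x)\le C(n,p,C_w)\,d_\omega(x)^2\,w^\#(x)+C_\kappa\sqrt\eta .$$

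**Proof.** Write $d=d_\omega(x)$, and let $r$ be the distance from $x$ to $\{G\le0\}$.

We first show that $r\le4d$. Otherwise $B(x,4d)$ is good. By (R4) and $d\le C_5$, on $B(x,2d)$ we have
$$0\le\Delta U=n+\operatorname{tr}_\omega\Theta\le C_6d^{-2}.$$
Harnack's inequality for $U+C_3$ gives $U\le C_7$ on the closed ball $\overline B(x,d)$. If $\kappa<1/C_7$, this closed ball lies in $\Omega$, contrary to the definition of $d$.

Thus $B=B(x,r)$ is good, and (W) applies to it. Put $m=\sup_{B/8}w\le w^\#(x)$. On $B$ we have $G>0$ and
$$|\Delta G|\le2w\le2C_w\,m\,s^{-p}.$$
Harnack's inequality gives $\inf_{B/2}G\ge cG(x)-Cmr^2$.

Let $g_0=e^{Ns}-1$, and let $g_1$ solve
$$g_1''-Ng_1'=s^{-p},\qquad g_1(0)=g_1'(0)=0.$$
Since $p<1$, the function $g_1$ is increasing and belongs to $C^1[0,\frac12]$. Suppose that $G(x)$ exceeds a sufficiently large multiple of $mr^2$; otherwise there is nothing to prove. By (R1) and the maximum principle, with suitable $c',C'>0$,
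$$G\ge c'G(x)\,g_0(s)+C'mr^2g_1(s)\qquad\text{on the annulus }0<s<\tfrac12 .$$

Take a minimizing geodesic from $x$ to a nearest point $x_0\in\{G=0\}$. Differentiating along it at $x_0$ gives $|\nabla G(x_0)|\ge c''G(x)/r$. By (3.6) and $r\le4C_5$, we conclude that $G(x)\le C_\kappa\sqrt\eta$. ∎

The set $E$ lies in $\{U_0\le C_2+C_4\}$, a compact set independent of $\eta$. So $\int_E\Theta\wedge\omega^{n-1}\le C_\kappa$, again by the Chern–Levine–Nirenberg inequality.

Insert Lemma 3.5 into Lemma 3.4. Fix $\kappa$ satisfying the finitely many smallness conditions above, and then take $\eta$ small. This proves (3.1) with $C_0+1$ in place of $\varepsilon$, and hence Theorem 2. ∎

### 3.6. End of the proof of the Main Theorem

Let $I=\sup_\omega I_\omega(\Theta)<\infty$. Exhaust $D$ by smooth strongly pseudoconvex domains $D_k\Subset D$. Let $\varrho_k$ be mollifiers of radii $\varepsilon_k\to0$, small compared with $\operatorname{dist}(D_k,\partial D)$. Put
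$$\Theta_k=\Theta*\varrho_k,\qquad\varphi_k=\Big(\sup_{|a|\le2\varepsilon_k}\varphi(\cdot+a)\Big)*\varrho_k+\varepsilon_k|z|^2 .$$
Then $\varphi_k\to\varphi$ pointwise, and the $\varphi_k$ are locally uniformly bounded above. Moreover $\varphi_k(z)\ge\varphi(z+a)$ for $|a|\le\varepsilon_k$.

Consequently, each translate by such an $a$ of a test metric for $e^{-\varphi_k}\beta^n$ on $D_k$ is a test metric for $\nu$. Averaging over $a$ shows that all Blaschke integrals of $\Theta_k$ for $e^{-\varphi_k}\beta^n$ are at most $I$.

Theorem 2 with $w=1$ gives functions $u_k$ with $dd^cu_k\ge\Theta_k$ and
$$\int_{\overline D_{k-1}}|u_k|\,e^{-\varphi_k}\beta^n\le C_nI+1/k.$$
A subsequence converges in $L^1_{\rm loc}$ and almost everywhere to a psh function $u$ with $dd^cu\ge\Theta$. Fatou's lemma gives $\int|u|\,d\nu\le C_nI$. ∎

## 4. Weights depending on the distance to the boundary

Let $D$ and $\alpha$ be as in Theorem 1, and write $\alpha=\alpha^+-\alpha^-$. In 4.1 and 4.2 we assume that $\Theta$ is smooth near $\overline D$. Then
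$$X:=\inf\Big\{\int_D|u|\,\delta^\alpha\beta^n:\ u\text{ psh},\ dd^cu\ge\Theta\Big\}<\infty,$$
as a large multiple of $|z|^2$ shows. We prove that $X\le CM$. The constants depend only on $n$, $\alpha$, the diameter of $D$ and $C^2$ bounds for $\partial D$. They are therefore uniform for the domains $D_\varepsilon=\{\delta>\varepsilon\}$ with small $\varepsilon$.

### 4.1. The Euclidean distance on good balls

The function $\delta$ is $C^2$ with bounded Hessian in a collar $\{\delta<2\delta_0\}$. Since $-\log\delta$ is psh, we have $dd^c\delta\le0$ on $\ker\partial\delta$. Hence
$$dd^c\delta(Y,\overline Y)\le C|Y|\,|\partial\delta(Y)|\quad\text{for all vectors }Y.$$
It follows that for $0<\tau<1$ the function $v=\min(\delta,\delta_0)^\tau$ satisfies
$$dd^cv\le C_\tau\,v\,\beta\quad\text{in }D.\tag{4.1}$$
Take $\tau=\frac12$. By (R4) and (R3), every good ball $B\subset D$ satisfies
$$\operatorname{av}_{B/2}\delta^{1/2}\le C\inf\nolimits_{B/2}\delta^{1/2}.\tag{4.2}$$
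In particular, the infimum of $\delta$ over $\frac12B$ is comparable to its infimum over any sub-ball of comparable radius.

For $\alpha\ge0$ take $\varphi=-\alpha\log\delta$ and $w=1$. For $\alpha<0$ take $\varphi=2k|z|^2$ and a smooth function $w$ with $\frac12\delta^\alpha\le w\le2\delta^\alpha$.

**Lemma 4.1.** *If $-1<\alpha<0$ and $k$ is large, then (W) holds on every $D_1\Subset D$, with constants independent of $D_1$.*

**Proof.** Suppose that $\operatorname{Ric}\ge k\beta-r^{-2}\omega$ on a good ball $B(x,r)$, and put $T=\operatorname{tr}_\omega\beta$. Bochner's formula for the functions $z_j$ gives
$$\Delta T\ge kT^2/n-T/r^2 .$$
At a maximum point of $\chi^4T$, with $\chi$ from (R2), this gives $\chi^2T\le C(n)/(kr^2)$. So $T(x)\le C(n)/(kr^2)$. Applying the same argument to the balls $B(y,s(y)r)$, we get $T\le C(n)/(ks^2r^2)$ throughout $B$.

Choose $\tau<1<\lambda$ with $p:=|\alpha|\lambda/\tau<1$. By (4.1),
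$$r^2\Delta v\le C(n)\,C_\tau\,k^{-1}s^{-2}\,v .$$
The function $g=s^\lambda e^{Ns}$ satisfies $g''-Ng'\ge\lambda(\lambda-1)s^{-2}g$. So for large $k$, (R1) and the comparison principle give
$$v\ge c\,s^\lambda\inf\nolimits_{B/2}v\quad\text{on }B.$$
Raise this to the power $\alpha/\tau$ and use (4.2). The result is (W). ∎

For $\alpha\ge0$ we apply the Main Theorem. For $\alpha<0$ we apply Theorem 2 on an exhaustion of $D$ and pass to the limit as in 3.6. In both cases,
$$X\le C\sup_\omega J_\omega,\qquad J_\omega=\int_\Omega d_\omega^2\,w^\#\,\Theta\wedge\omega^{n-1},\tag{4.3}$$
where $\omega$ ranges over the test metrics for $\delta^{\alpha^+}\beta^n$.

### 4.2. Estimate of the Blaschke integrals

**Lemma 4.2.** *Let $u$ be psh on $D$ with $dd^cu\ge\Theta$, and let $L\ge2$. For every test metric in (4.3),*
$$J_\omega\le C\,\varepsilon(L)\int_D|u|\,\delta^\alpha\beta^n+C_LM,\qquad \varepsilon(L)=\frac1L\int_{1/(L+1)}^1t^{\alpha-1}\,dt .$$

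**Proof.** Choose $c_1>0$ and finitely many unit vectors $\mathbf e$ with the following property. Every subset of $D$ of Euclidean diameter less than $c_1$ that meets $\{\delta<c_1\}$ lies in one of the sets
$$O_{\mathbf e}=\Big\{z\in D:\ z+t\mathbf e\in D\ \text{ and }\ \tfrac12\le\tfrac d{dt}\delta(z+t\mathbf e)\le1\ \text{ for }0\le t\le c_1\Big\}.$$

Take a Whitney cover. By (R4), we can fix $\varepsilon_0$, independently of $\omega$ and $L$, so that each $8B_i$ has Euclidean diameter less than $c_1$. Put $m_i=\inf_{8B_i}\delta$. By (4.2), $w^\#\le Cm_i^{-\alpha^-}$ on $B_i$.

Let $\Theta_a$ and $u_a$ be the pullbacks under $z\mapsto z+a$, and set
$$h_i(a)=r_i^2\int\chi_i^2\,\Theta_a\wedge\omega^{n-1}.$$
Then $J_\omega\le C\sum_im_i^{-\alpha^-}h_i(0)$.

*Step 1: translation.* Since $\Theta$ is closed, $\frac d{dt}\Theta_{ta}=d(\iota_a\Theta_{ta})$. Since it is positive,
$$|\iota_a\Theta|_\omega^2\le C|a|^2\operatorname{tr}_\beta\Theta\,\operatorname{tr}_\omega\Theta.$$
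Stokes' formula and the Cauchy–Schwarz inequality give
$$\Big|\frac d{dt}h_i(ta)\Big|\le C|a|\,h_i(ta)^{1/2}\Big(\int_{2B_i}\operatorname{tr}_\beta\Theta_{ta}\,\omega^n\Big)^{1/2}.$$
Hence, provided the translates stay in $D$,
$$h_i(0)\le2h_i(a)+C|a|^2\int_0^1\!\!\int_{2B_i}\operatorname{tr}_\beta\Theta_{ta}\,\omega^n\,dt.\tag{4.4}$$

*Step 2: balls with $Lm_i\ge c_1$.* Average (4.4) over $|a|\le c_1/(2L)$. On $2B_i$, the average of $\Theta_a$ is at most $C_LM\beta$. Moreover $r_i^2\operatorname{tr}_\omega\beta\le C$ there, by (R4). Since $\omega^n\le C\beta^n$ and the balls have bounded overlap, both terms of (4.4) sum to at most $C_LM$.

*Step 3: balls with $Lm_i<c_1$.* Choose $\mathbf e$ with $8B_i\subset O_{\mathbf e}$, and let $a=t\mathbf e$ with $0\le t\le Lm_i$. By (2.1),
$$h_i(a)\le C\int_{2B_i}|u_a|\,\omega^n.$$
The function $u_a$ is $\omega$-subharmonic. Apply (R3) first to $u_a^+$ on $8B_i$, and then to $\sup_{4B_i}u_a^+-u_a$ on $4B_i$. This gives the first inequality in
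$$\operatorname{av}_{2B_i}|u_a|\le C\big(\operatorname{av}_{8B_i}|u_a|^{1/5}\big)^5\le C\operatorname{av}_{8B_i}\big(|u_a|\,m_i^2/\delta^2\big).$$
The second follows from Hölder's inequality and (4.2), applied to the good ball $16B_i$.

Now average (4.4) over $t\in[0,Lm_i]$. We have $m_i^{1-\alpha^-}\le\delta^{1-\alpha^-}$ on $8B_i$ and $\omega^n\le\delta^{\alpha^+}\beta^n$. Therefore
$$\begin{aligned}m_i^{-\alpha^-}h_i(0)\le{}&\frac CL\int_{8B_i}\delta(z)^{\alpha-1}\int_0^{\min(L\delta(z),\,c_1)}|u(z+t\mathbf e)|\,dt\,\beta^n\\&+CL\int_{8B_i}\delta(z)^{\alpha+1}\int_0^{c_1}\operatorname{tr}_\beta\Theta(z+t\mathbf e)\,dt\,\beta^n .\end{aligned}$$

Sum over $i$ using bounded overlap, and substitute $y=z+t\mathbf e$. For fixed $y$, the map $t\mapsto\delta(y-t\mathbf e)$ is bi-Lipschitz on the set where $y-t\mathbf e\in O_{\mathbf e}$. Its values lie in $(0,\delta(y)]$. In the first integral they lie in $[\delta(y)/(L+1),\delta(y)]$.

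Thus the first terms sum to at most $C\varepsilon(L)\int|u|\delta^\alpha\beta^n$, and the second terms to at most $CLM$. ∎

Since $\alpha>-1$, we have $\varepsilon(L)\to0$ as $L\to\infty$. For large $L$, (4.3) and Lemma 4.2 give $X\le\frac12X+CM$. As $X$ is finite,
$$X\le CM.\tag{4.5}$$

### 4.3. Proofs of Theorem 1 and Corollary 1

**Proof of Theorem 1(a).** Let $\Theta$ be any closed positive current with $M<\infty$. Mollify it at scale $\varepsilon/2$ and apply (4.5) on $D_\varepsilon$, whose boundary distance is $\delta-\varepsilon$. For $z\in D_\varepsilon$ and $|a|\le\varepsilon/2$ we have $\delta(z)-\varepsilon\le\delta(z+a)$. So the weighted mass of the mollified current on $D_\varepsilon$ is at most $M$.

We obtain psh functions $u_\varepsilon$, whose complex Hessians dominate the mollified currents, with
$$\int_{D_\varepsilon}|u_\varepsilon|(\delta-\varepsilon)^\alpha\beta^n\le CM.$$
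A subsequential limit $u$ as $\varepsilon\to0$ has the required properties, by Fatou's lemma. ∎

**Proof of Theorem 1(b).** Assume (1.1), and take $u$ from part (a) for $\Theta_Z$. As in Corollary 2, some $f\not\equiv0$ with $\int|f|^2e^{-2u}\beta^n<\infty$ vanishes on $Z$. We have
$$\log^+|f|\le|u|+\log^+(|f|e^{-u}).$$
The last term lies in every $L^q(D)$ with $q<\infty$, while $\delta^\alpha\in L^{q'}(D)$ for some $q'>1$. Hence $f\in N_\alpha(D)$.

The converse is classical. Let $0\not\equiv f\in N_\alpha(D)$ and $u=\log|f|$, and fix a point where $u$ is finite. The Euclidean Green function of $D_\varepsilon$ with this pole is at least $c(\delta-\varepsilon)$. The Poisson kernel at this point is bounded above and below, uniformly for small $\varepsilon$. The Poisson–Jensen formula gives
$$\int_{\partial D_\varepsilon}u^-+\int_{D_\varepsilon}(\delta-\varepsilon)\,dd^cu\wedge\beta^{n-1}\le C\Big(1+\int_{\partial D_\varepsilon}u^+\Big).$$
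Multiply by $\varepsilon^\alpha$ and integrate over small $\varepsilon$. We obtain (1.1) for the divisor of $f$, and also $\log|f|\in L^1(\delta^\alpha)$. ∎

**Proof of Corollary 1.** Necessity follows from the last two conclusions. For sufficiency, take a nonzero $f\in N_\alpha(D)$ vanishing on the polar divisor of $\Phi$. Then $\Phi f$ is holomorphic, and $\log^+|\Phi f|\le\log^+|\Phi|+\log^+|f|$. ∎

### 4.4. Prospects and concluding remarks

Two questions lie outside these results.

- The function in Theorem 1 may have zeros outside $Z$. We make no claim that (1.1) characterizes exact zero divisors on general pseudoconvex domains.
- The Nevanlinna class itself, corresponding to $\alpha=-1$, is not covered. The hypothesis $\alpha>-1$ is used essentially twice: to obtain $p<1$ in Lemma 4.1, and to obtain $\varepsilon(L)\to0$ in Lemma 4.2.
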